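\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\conv}{\rightsquigarrow}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Gibbs measures and dynamics of nonlinear Schr\"odinger equations as limits of many-body quantum states in infinite volume}
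\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the renormalized Hartree equation on $\R^d$, $d=1,2,3$, and its Gibbs measures from a Bose gas in thermal equilibrium. Temperature and volume tend to infinity at arbitrary relative speeds. The interaction is smooth and of positive type, and neither its strength nor the chemical potential is restricted. Every limit point of the grand canonical state is an infinite-volume Gibbs measure. Every such measure carries a global Hartree flow, unique among translation-invariant stationary solutions, and the many-body time evolution converges to this flow uniformly in the volume. No decay of correlations is used. The proof rests on entropy bounds per unit volume, on large-field estimates from an auxiliary Langevin equation, and on a bound for the density response in which the length of a time interval serves as a semiclassical parameter.
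\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Consider complex fields $u$ on $\R^d$, $d\le3$, with the formal Hamilton function
\begin{equation}\label{H}
H(u)=\int\dd x\,\bigl(|\nabla u|^2+(1-\mu)|u|^2\bigr)+\frac12\int\dd x\,\dd y\,{:}|u(x)|^2{:}\,w(x-y)\,{:}|u(y)|^2{:}\,.
\end{equation}
Here $\mu\in\R$ is a chemical potential and the colons denote Wick ordering. With $h=-\Delta+1$, the equation of motion is the nonlinear Schr\"odinger, or Hartree, equation
\begin{equation}\label{NLS}
\ii\partial_tu=(h+V)u\,,\qquad V=w*{:}|u|^2{:}-\mu\,.
\end{equation}
The Gibbs measure $\ee^{-H(u)}\dd u$ and equation \eqref{NLS} form the classical field description of a Bose gas near condensation. Physicists use it to study the phase transition and transport, both of which belong to infinite systems. One therefore wants to know that the description remains accurate as the volume grows.

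In finite volume the static problem is well understood. Lewin, Nam, and Rougerie \cite{LNR15} solved it for $d=1$. Fr\"ohlich, Knowles, Schlein, and Sohinger \cite{FKSS17} reached $d=2,3$ for a modified thermal state, and the modification was removed in \cite{LNR21,FKSS22}. The local theories $\Phi^4_2$ and $\Phi^4_3$ were obtained in \cite{FKSS25,NZZ25}. Time-dependent correlations were treated for $d=1$ in \cite{FKSS19}, and recently for the Hartree equation on $\mathbb T^2$ and $\mathbb T^3$ by Nam, Zhu, and Zhu \cite{NZZ26}. The last paper is the closest to ours. All these works fix a torus or a trap. For weakly interacting gases on a lattice, the static limit in infinite volume was established by a cluster expansion in \cite{FKSS23}.

In infinite volume even the classical dynamics is delicate. Typical fields do not decay, and \eqref{NLS} propagates at infinite speed. Invariant flows on the line were constructed by Bourgain \cite{B00} and by Bringmann and Staffilani \cite{BS}. For the cubic equation on the plane, Barashkov and Laarne \cite{BL} proved a weak form of invariance. For $d=2,3$ a unit ball contains infinite mass, carried by fast waves that arrive from arbitrarily far away.

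In this paper we take the thermodynamic limit together with the classical field limit, for the state and for the dynamics, at every chemical potential. Our results are Theorems \ref{thm:flow}--\ref{thm:uniform}. They cover the parameters at which the gas is expected to be critical or condensed.

\subsubsection*{Conventions}
Throughout, $\mu\in\R$ is fixed and
\[
w\in C_c^\infty(\R^d)\ \text{is real and even},\qquad \hat w\ge0\,,\qquad\hat w(0)=\textstyle\int w>0\,.
\]
Constants $C,c$, and those implied by $\lesssim$, may depend on $w$ and $\mu$. Scalar products are linear in the second argument, $\jb x=(1+|x|^2)^{1/2}$, and $\mathfrak S^p$ are the Schatten classes. For $x\in\Z^d$ let $Q_x=x+[0,1)^d$ and $\zeta_x=\zeta(\cdot-x)$, where $\zeta\in C_c^\infty$ equals one near $Q_0$. We write $\norm u_{s,x}=\norm{\zeta_xu}_{H^s}$, and $|V|_{r,x}$ for the $C^r$ norm of $V$ on the support of $\zeta_x$.

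\subsection{The classical system and Gibbs measures}
Let $G=h^{-1}$ on $L^2(\R^d)$. An operator $a$ is \emph{supported} in a cube $K$ if $a=1_Ka1_K$. Set $\tn a=\norm{G^{1/2}aG^{1/2}}_{\mathfrak S^2}$. Since $1_KG1_K\in\mathfrak S^2$ for $d\le3$,
\begin{equation}\label{HS}
\tn a\le C_K\norm a\qquad\text{if $a$ is supported in $K$.}
\end{equation}
If $a$ is self-adjoint with a kernel in $C_c^\infty$, define $N(a)=\sca u{au}-\tr(Ga)$ for $u\in\mathcal S'(\R^d)$.

Fix a real even function $\psi$ with $\psi(0)=1$ and $\check\psi\in C_c^\infty$. For real $\theta\in C_c^\infty$ let $a_M[\theta]$ be the Weyl quantization of $\theta(x)\psi(k/M)$. Its kernel is in $C_c^\infty$, and
\begin{equation}\label{tail}
\tn{\theta-a_M[\theta]}^2=c\int\dd p\,\dd k\,\frac{|\hat\theta(p)|^2\,|1-\psi(k/M)|^2}{\jb{k+p/2}^2\jb{k-p/2}^2}\lesssim\frac{\norm\theta_{H^2}^2}M\,.
\end{equation}
The potential $V=V(u)$ in \eqref{NLS} is defined as the limit in $C^\infty(\R^d)$, along dyadic $M\to\infty$, of
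\[
V_M(x)=N\bigl(a_M[w(x-\cdot)]\bigr)-\mu\,,
\]
whenever this limit exists. For $f\in C_c^\infty(\R^d;\mathbb C)$ we write
\[
\ell_f(u)=2\re\sca fu\,,\qquad e_f=\ee^{\ii\ell_f}\,,\qquad B_f(u)=2\re\sca{(h+V)f}u\,.
\]
Thus $B_f$ is the derivative of \eqref{H} in the direction $f$. A \emph{trigonometric polynomial} is a finite linear combination of functions $e_f$.

\begin{definition}\label{def:gibbs}
A \emph{Gibbs measure} is a translation-invariant probability measure $\nu$ on $\mathcal S'(\R^d)$ with the following properties.
\begin{itemize}
\item[(G1)] $\int|N(a)|\,\dd\nu\le C_K\tn a$ for every cube $K$ and every $a$ as above that is supported in $K$.
\item[(G2)] $\int|\partial^\beta V(0)|^2\,\dd\nu<\infty$ for every multi-index $\beta$.
\item[(G3)] $\int\partial_fp\,\dd\nu=\int p\,B_f\,\dd\nu$ for every $f\in C_c^\infty$ and every trigonometric polynomial $p$.
\end{itemize}
\end{definition}

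By (G1), \eqref{tail}, and Sobolev embedding, $V$ exists almost surely and
\begin{equation}\label{VM}
\int|\partial^\beta(V-V_M)(x)|\,\dd\nu\le C_\beta M^{-1/2}\,.
\end{equation}
Applying (G1) to finite-rank approximations of $\zeta_xG\zeta_x$ gives $\int\norm u_{-1,x}^2\,\dd\nu<\infty$. Hence $B_f\in L^1(\nu)$. Condition (G3) is the integration by parts formula for $\ee^{-H}\dd u$. It is a form of the classical KMS condition; see \cite{AS}. We make no claim that $\nu$ is unique.

A \emph{solution} of \eqref{NLS} is a continuous path in $\mathcal S'$ such that $V(u(t))$ exists for almost every $t$, $Vu\in L^1_{\rm loc}(\dd t;H^{-1}_{\rm loc})$, and \eqref{NLS} holds in the sense of distributions.

\subsection{The quantum system}
Let $\Lambda=(\R/L\Z)^d$ and let $\tau\ge1$ be the temperature. We suppress $L$ in the notation. A compactly supported function on $\R^d$ is viewed as a function on $\Lambda$ once $L$ is large. On the bosonic Fock space over $L^2(\Lambda)$ we use the rescaled field $\phi_\tau$, for which $[\phi_\tau(x),\phi_\tau^*(y)]=\tau^{-1}\delta(x-y)$. The free Hamiltonian is $H_{\tau,0}=\tau^{-1}\dd\Gamma(h)$. Its Green function and density are
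\[
G_\tau=\frac1{\tau(\ee^{h/\tau}-1)}\le h^{-1}\,,\qquad\varrho_\tau=G_\tau(x;x)\lesssim\tau^{1/2}\,.
\]
The many-body Hamiltonian is $H_\tau=H_{\tau,0}+W_\tau$, with
\[
W_\tau=\frac12\int\dd x\,\dd y\,n_\tau(x)\,w(x-y)\,n_\tau(y)\ge0\,,\qquad n_\tau(x)=\phi_\tau^*(x)\phi_\tau(x)-\varrho_\tau-\frac\mu{\hat w(0)}\,.
\]
Up to a constant, $\tau H_\tau$ is the usual Hamiltonian $-\sum_i\Delta_i+\tau^{-1}\sum_{i<j}w(x_i-x_j)$ with a renormalized chemical potential, as in \cite{FKSS17}. The thermal state and the time evolution are
\[
\Gamma=\frac{\ee^{-H_\tau}}{\tr\ee^{-H_\tau}}\,,\qquad\rho_\tau(A)=\tr(\Gamma A)\,,\qquad A(t)=\ee^{\ii t\tau H_\tau}A\,\ee^{-\ii t\tau H_\tau}\,.
\]
We write $\Gamma_0$ and $\rho_{\tau,0}$ for the free state. Let $\Phi(f)=\phi_\tau(f)+\phi_\tau^*(f)$ and $\hat e_f=\ee^{\ii\Phi(f)}$. By linearity this defines the quantization $\hat p$ of any trigonometric polynomial $p$.

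\subsection{Results}
We first state the result on the classical dynamics.

\begin{theorem}[The flow]\label{thm:flow}
Let $d\le3$ and let $\nu$ be a Gibbs measure. There are measurable maps $S_t\colon\mathcal S'\to\mathcal S'$, $t\in\R$, with the following properties.
\begin{itemize}
\item[(i)] For $\nu$-almost every $u$, the path $t\mapsto S_tu$ is a solution of \eqref{NLS} with $S_0u=u$.
\item[(ii)] Each $S_t$ preserves $\nu$. Almost everywhere, $S_t$ commutes with translations and $S_{t+s}=S_tS_s$.
\item[(iii)] Let $u(\cdot)$ be a random solution such that, for every $t$, $u(t)$ has law $\nu$ and the law of $(u(0),u(t))$ is translation invariant. Then $u(t)=S_tu(0)$ almost surely.
\end{itemize}
\end{theorem}

Our main result derives $\nu$ and $S_t$ from the Bose gas.

\begin{theorem}[Convergence]\label{thm:main}
Let $d\le3$. Every sequence of parameters with $\tau\to\infty$ and $L\to\infty$ has a subsequence along which
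\begin{equation}\label{static}
\rho_\tau(\hat e_f)\to\int e_f\,\dd\nu\qquad(f\in C_c^\infty)
\end{equation}
for some Gibbs measure $\nu$. Along any sequence with $\tau,L\to\infty$ that satisfies \eqref{static},
\begin{align}
\rho_\tau\bigl(\hat e_{f_1}(t_1)\cdots\hat e_{f_k}(t_k)\bigr)&\to\int e_{f_1}(S_{t_1}u)\cdots e_{f_k}(S_{t_k}u)\,\nu(\dd u)\,,\label{multi}\\
\rho_\tau\bigl(\phi_\tau^*(f_1)(t_1)\,\phi_\tau(f_2)(t_2)\bigr)&\to\int\sca{S_{t_1}u}{f_1}\sca{f_2}{S_{t_2}u}\,\nu(\dd u)\label{two}
\end{align}
for all $k$, all $t_i\in\R$, and all $f_i\in C_c^\infty$.
\end{theorem}

By a diagonal argument, the theorem also covers taking the thermodynamic limit first. The subsequence only selects a Gibbs measure. The statement about the dynamics has a form that involves no subsequences.

\begin{theorem}[Uniformity in the volume]\label{thm:uniform}
For every $t\in\R$, $g\in C_c^\infty$, and $\varepsilon>0$ there are a trigonometric polynomial $p$ and numbers $\tau_0,L_0$ such that
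\[
\rho_\tau\bigl(|\hat e_g(t)-\hat p|^2\bigr)\le\varepsilon\qquad\text{for all }\tau\ge\tau_0,\ L\ge L_0\,,
\]
and $\int|e_g\circ S_t-p|^2\,\dd\nu\le\varepsilon$ for every limit $\nu$ in \eqref{static}.
\end{theorem}

\begin{remark}
Several questions are not settled here. We obtain no rate of convergence, and beyond two points we treat bounded observables and not moments of the field. We do not decide whether the gas condenses. Finally, $w$ is fixed and smooth. In particular, our method falls short of the uniqueness problem for the local cubic equation with $\Phi^4_3$ data.
\end{remark}

\subsection{Strategy of proof}
The outer scheme is taken from \cite{NZZ26}. One symmetrizes two-time correlations with $\Gamma^{1/2}$, passes to a Liouville equation, represents its solutions by paths, and compares the potentials of two paths through a commutator. In \cite{NZZ26} the static limit is known beforehand, and the Gibbs measure has a density with respect to the free field. Neither is available here, and three further ingredients are needed.

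First, the relative entropy of $\Gamma$ with respect to $\Gamma_0$ is $O(L^d)$. We test it against sums of commuting translates of one local observable. This gives local bounds that are uniform in $\tau$ and $L$, and they suffice to identify the limiting generator. The Gibbs property then follows from the quantum KMS condition and a double commutator bound. Such bounds play a central role in \cite{LNR21}; see \cite{AFPR} for a derivation of the classical KMS condition when $d=1$.

Second, we show that under any Gibbs measure the potential and the coarse-grained phase space density have exponential tails. We use an energy estimate for the Langevin equation, in the tradition of \cite{DPD,MW,GH}.

Third, we prove uniqueness. The frequencies above $M$ contribute $O(M^{-1/2})$ to $V$. Those below $M$ have local mass of order $M$ when $d=3$, so a direct Lipschitz estimate is of no use. The response of their density to a change of the potential is a commutator. On a time interval of length $\hbar$ we regard its two factors as $\hbar$-pseudodifferential operators, which gains a factor $\hbar$. Each factor is an average along rays, and velocity averaging \cite{GLPS} replaces the mass $M$ by $\log M$. A related smoothing underlies the study of the Lindhard response in \cite{LS}. Errors therefore grow at most like $M^{Ct}$, and we conclude as in Yudovich's argument \cite{Y}.

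\subsection{Organization of the paper}
Section \ref{sec:quantum} identifies the limit points of the quantum system. Section \ref{sec:classical} contains the large-field bounds, and Section \ref{sec:unique} the uniqueness argument. The theorems are proved in Section \ref{sec:proofs}. Two appendices state the tools that we quote.

\section{The quantum problem}\label{sec:quantum}

Along solutions of \eqref{NLS}, the time derivative of $e_g$ is $\mathcal Le_g=\ii e_gB_{\ii g}$.

\begin{definition}
Let $\nu$ be a Gibbs measure. A \emph{transition family} for $\nu$ is a family $(P_t)_{t\in\R}$ of translation-invariant probability measures on $\mathcal S'\times\mathcal S'$, with both marginals equal to $\nu$, such that for all $f,g\in C_c^\infty$
\begin{equation}\label{liouville}
\int e_f\otimes e_g\,\dd P_t=\int e_fe_g\,\dd\nu+\int_0^t\dd s\int e_f\otimes\mathcal Le_g\,\dd P_s\,.
\end{equation}
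\end{definition}

Define $F_\tau(t;f,g)=\tr\bigl(\Gamma^{1/2}\hat e_f\Gamma^{1/2}\hat e_g(t)\bigr)$. This section proves the following statement.

\begin{proposition}\label{prop:quantum}
Every sequence with $\tau,L\to\infty$ has a subsequence along which $F_\tau(t;f,g)\to\int e_f\otimes e_g\,\dd P_t$ for all $t,f,g$, where $(P_t)$ is a transition family for a Gibbs measure $\nu$. The bounds in (G1) and (G2) do not depend on the subsequence.
\end{proposition}

\subsection{Preparations}
We use the norms
\[
\norm A_2=\norm{A\Gamma^{1/2}}_{\mathfrak S^2}\,,\qquad\norm A_1=\norm{\Gamma^{1/2}A\Gamma^{1/2}}_{\mathfrak S^1}\,.
\]
They satisfy $\norm{A^*RA'}_1\le\norm A_2\norm R\norm{A'}_2$, and $\norm A_1\le\rho_\tau(|A|)$ if $A$ is self-adjoint. For a bounded self-adjoint one-body operator $a$ put
\[
N_\tau(a)=\tau^{-1}\dd\Gamma(a)-\tr(G_\tau a)\,,\qquad V_\tau(x)=(w*n_\tau)(x)=N_\tau(w(x-\cdot))-\mu\,.
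\]
For fixed $\tau$ and $L$, all moments of the particle number and of $H_\tau$ are finite. This justifies the algebraic manipulations below.

Let $S$ be the relative entropy of $\Gamma$ with respect to $\Gamma_0$. Gibbs' variational principle and Wick's theorem give
\[
S+\rho_\tau(W_\tau)\le\rho_{\tau,0}(W_\tau)=\frac{L^d}2\biggl(\frac{\mu^2}{\hat w(0)}+\int\dd x\,w(x)\,G_\tau(x;0)^2+\frac{w(0)\varrho_\tau}\tau\biggr)\lesssim L^d\,.
\]
If $v$ is a real Schwartz function with $|\hat v|^2\lesssim\hat w$, then $\int(v*n_\tau)^2\lesssim W_\tau$. By translation invariance,
\begin{equation}\label{L2}
\norm{(v*n_\tau)(x)}_2\le C_v\,,\qquad\text{and in particular}\qquad\norm{\partial^\beta V_\tau(x)}_2\le C_\beta\,.
\end{equation}

\subsection{Local bounds from the entropy}

\begin{lemma}\label{lem:entropy}
Let $a$ be bounded, self-adjoint, and supported in a cube $K$.
\begin{itemize}
\item[(i)] $\limsup_{\tau,L\to\infty}\rho_\tau(|N_\tau(a)|)\le C_K\tn a$.
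\item[(ii)] If $a\ge0$, the negative part of $N_\tau(a)$ satisfies $\norm{N_\tau(a)_-}_2\le C_K\norm a$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $n\ge cL^d$ disjoint translates $K_i$ of $K$ in $\Lambda$, and let $a_i$ be the corresponding translates of $a$. The operators $A_i=N_\tau(a_i)$ commute. For a function $\varphi\ge0$, the variational principle and the Golden--Thompson inequality give
\begin{equation}\label{ent}
n\,\rho_\tau(\varphi(A_1))\le S+\log\rho_{\tau,0}\Bigl(\prod_i\ee^{\varphi(A_i)}\Bigr)\,.
\end{equation}
Let $b=\sum_ib_i$, where $b_i\le\tau$ is supported in $K_i$. Set $\beta_i=\tau(\ee^{b_i/\tau}-1)$ and $Y=G_\tau^{1/2}\sum_i\beta_iG_\tau^{1/2}$. If $Y\le\frac12$, then
\[
\log\rho_{\tau,0}(\ee^{N_\tau(b)})=-\tr\log(1-Y)-\tr(G_\tau b)\le\sum_i\tr G_\tau(\beta_i-b_i)+\tr Y^2\,.
\]
Take translates $\chi_i$ of a smooth cutoff, with $\chi_i=1$ on $K_i$. The map $f\mapsto(\chi_if)_i$ is bounded from $H^1(\Lambda)$ to $\bigoplus_iH^1(\R^d)$. Hence $\norm Y\lesssim\max_i\tn{\beta_i}$ and $\tr Y^2\lesssim\sum_i\tn{\beta_i}^2$. Also $0\le\beta_i-b_i\le b_i^2/\tau$. Therefore, if $Y\le\frac12$,
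\begin{equation}\label{mgf}
\log\rho_{\tau,0}(\ee^{N_\tau(b)})\le C_K\sum_i\bigl(\tau^{-1/2}\norm{b_i}^2+\tn{\beta_i}^2\bigr)\,.
\end{equation}

For (i), take $b_i=\pm sa_i$ with $s=c/\tn a$ and $c$ small. By \eqref{HS}, $\tn{\beta_i}\le c+o(1)$, so \eqref{mgf} applies for large $\tau$. Now use \eqref{ent} with $\varphi(y)=s|y|$ and $\ee^{s|y|}\le\ee^{sy}+\ee^{-sy}$.

For (ii), assume $\norm a=1$ and take $b_i=-s_ia_i$ with $s_i\ge0$. Then $Y\le0$ and $\norm{\beta_i}\le s_i$, so \eqref{mgf} is at most $C\sum_is_i^2$. We have
\[
\ee^{\varepsilon y_-^2}\le1+\frac1{\sqrt{\pi\varepsilon}}\int_0^\infty\dd s\,\ee^{-sy-s^2/4\varepsilon}\,.
\]
For small $\varepsilon$ and $\varphi(y)=\varepsilon y_-^2$, the right-hand side of \eqref{ent} is therefore $O(n)$.
\end{proof}

\begin{lemma}\label{lem:four}
If $f$ is supported in a cube $K$, then $\rho_\tau(\Phi(f)^4)\le C_K\norm f_{L^2}^4$.
\end{lemma}

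\begin{proof}
Since $\hat w>0$ near the origin, there is an even Schwartz function $v\ge1_K$ with $|\hat v|^2\lesssim\hat w$. Write $v-1_K=\sum_xv_x$, where $v_x\ge0$ is supported in $Q_x$ and $\sum_x\norm{v_x}_\infty<\infty$. Second quantizations of multiplication operators commute, and
\[
N_\tau(1_K)\le|N_\tau(v)|+\sum_xN_\tau(v_x)_-\,.
\]
By \eqref{L2} and Lemma \ref{lem:entropy}(ii), $\norm{N_\tau(1_K)_+}_2\lesssim1$. Let $\norm f=1$. Then
\[
0\le\phi_\tau^*(f)\phi_\tau(f)\le1+N_\tau(1_K)_++N_\tau(1_K-ff^*)_-\,,
\]
and again all terms commute. Hence $\norm{\phi^*_\tau(f)\phi_\tau(f)}_2\lesssim1$, which implies the claim.
\end{proof}

\subsection{Compactness}
Conjugation by $\hat e_g$ shifts the field: $\hat e_g^*\phi_\tau\hat e_g=\phi_\tau+\ii g/\tau$. For real $\theta$ it follows that
\begin{equation}\label{shift}
\hat e_g^*N_\tau(\theta)\hat e_g=N_\tau(\theta)+\frac{\Phi(\ii\theta g)}\tau+\frac{\sca g{\theta g}}{\tau^2}\,,\qquad[N_\tau(\theta),\Phi(f)]=-\frac\ii\tau\Phi(\ii\theta f)\,.
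\end{equation}
Fix $g$. Choose a smooth cutoff $\chi$ that equals one on the support of $g$ and is supported in the interior of a cube. Let $(\omega_\alpha)$ be the real trigonometric basis of that cube, and put
\[
V_{\tau,\alpha}=\int V_\tau\chi\omega_\alpha\,,\qquad w_{\alpha\beta}=\sca{\chi\omega_\alpha}{w*(\chi\omega_\beta)}\,,\qquad\eta_\alpha=\Phi(\ii g\omega_\alpha)+\frac1\tau\int|g|^2\omega_\alpha\,.
\]
The quantities $\norm{V_{\tau,\alpha}}_2$, $\norm{w*(\chi\omega_\alpha)}_\infty$, and $w_{\alpha\beta}$ decay faster than any power of the indices, uniformly in $\tau$ and $L$. The norms $\norm{\eta_\alpha}_2$ are bounded. Expanding the shifted Hamiltonian gives
\begin{equation}\label{expand}
\tau(\hat e_g^*H_\tau\hat e_g-H_\tau)=\Phi(\ii hg)+\frac{\sca g{hg}}\tau+\frac12\sum_\alpha(V_{\tau,\alpha}\eta_\alpha+\eta_\alpha V_{\tau,\alpha})+\frac1{2\tau}\sum_{\alpha,\beta}w_{\alpha\beta}\eta_\alpha\eta_\beta\,.
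\end{equation}
Add the same identity for $-g$. The terms of order one cancel. In an eigenbasis of $H_\tau$, with energies $E_i$ and Gibbs weights $p_i$, we obtain
\begin{equation}\label{double}
\sum_{i,j}(p_i-p_j)(E_j-E_i)|(\hat e_g)_{ij}|^2=\rho_\tau\bigl(\hat e_g^*H_\tau\hat e_g+\hat e_gH_\tau\hat e_g^*-2H_\tau\bigr)\le C_g\tau^{-2}\,.
\end{equation}
Since $4(\sqrt p-\sqrt q)^2\le(p-q)\log(p/q)$, this implies
\begin{equation}\label{central}
\norm{[\hat e_g(t),\Gamma^{1/2}]}_{\mathfrak S^2}\le C_g\tau^{-1}\qquad(t\in\R)\,.
\end{equation}
Next, multiply \eqref{expand} on the left by $\ii\hat e_g$ and reorder the factors using \eqref{shift}. We find
\begin{equation}\label{gen}
D_g:=\ii\tau[H_\tau,\hat e_g]=\ii\hat e_g\Phi(\ii hg)+\ii\sum_\alpha V_{\tau,\alpha}\,\hat e_g\,\Phi(\ii g\omega_\alpha)+O(\tau^{-1})\,,
\end{equation}
where the error is measured in $\norm\cdot_1$. In particular $\norm{D_g}_1\le C_g$.

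We have
\begin{equation}\label{Fder}
\partial_tF_\tau(t;f,g)=\tr\bigl(\hat e_f(-t)\,\Gamma^{1/2}D_g\Gamma^{1/2}\bigr)\,,
\end{equation}
so $F_\tau$ is uniformly Lipschitz in $t$. It is equicontinuous in $f$ and $g$, because $\norm{\Phi(f)}_2\lesssim\sum_x\norm f_{L^2(Q_x)}$ and
\begin{equation}\label{weyl}
\hat e_f\hat e_g=\ee^{-\ii\im\sca fg/\tau}\hat e_{f+g}\,.
\end{equation}
We pass to a subsequence along which $F_\tau$ converges pointwise. The limit is positive definite in $(f,g)$, as one sees by expanding $\norm{\sum_ic_i\hat e_{g_i}(t)\Gamma^{1/2}\hat e_{f_i}}^2_{\mathfrak S^2}$ and using \eqref{weyl}. By Minlos' theorem it is the characteristic functional of a translation-invariant measure $P_t$. Both marginals equal the measure $\nu$ defined by \eqref{static}. By \eqref{central}, $P_0$ is concentrated on the diagonal.

For a trigonometric polynomial $q$, \eqref{weyl} gives $\norm{\hat q}_2\to\norm q_{L^2(\nu)}$. Also $\limsup\norm{\hat q}\le\sup|q|$, since $\hat q$ differs by $O(\tau^{-1})$ in norm from the anti-Wick quantization of $q$.

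\subsection{Convergence of the generator}
For a sequence of operators $A_\tau$ and a function $A\in L^1(\nu)$, we write $A_\tau\conv A$ if for each $\varepsilon>0$ there is a trigonometric polynomial $p$ with
\[
\norm{A-p}_{L^1(\nu)}+\limsup\norm{A_\tau-\hat p}_1\le\varepsilon\,.
\]
This relation is linear and is closed under approximation in these two norms. It implies
\begin{equation}\label{test}
\tr\bigl(\hat q(-t)\,\Gamma^{1/2}A_\tau\Gamma^{1/2}\bigr)\to\int q\otimes A\,\dd P_t\,.
\end{equation}
Taking $t=0$ and varying $q$, we get $\norm A_{L^r(\nu)}\le\limsup\norm{A_\tau}_r$ for $r=1,2$ and self-adjoint $A_\tau$.

\begin{lemma}\label{lem:gen}
The measure $\nu$ satisfies (G1) and (G2), and $D_g\conv\mathcal Le_g$.
\end{lemma}

\begin{proof}
The function $s_f=\varepsilon^{-1}\sin(\varepsilon\ell_f)$ is a trigonometric polynomial. By Lemma \ref{lem:four} and Fatou's lemma,
\begin{equation}\label{sine}
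\norm{\Phi(f)-\hat s_f}_2+\norm{\ell_f-s_f}_{L^2(\nu)}\le C_f\,\varepsilon\,.
\end{equation}
Hence $\hat e_g\Phi(f)\conv e_g\ell_f$ and $\Phi(f)\Phi(f')\conv\ell_f\ell_{f'}$. A kernel $a\in C_c^\infty$ is a rapidly convergent sum of products of test functions, and $\tr(G_\tau a)\to\tr(Ga)$. Thus $N_\tau(a)\conv N(a)$, and (G1) follows from Lemma \ref{lem:entropy}(i).

Apply the same lemma to $a=\theta-a_M[\theta]$ and use \eqref{tail}. This gives $N_\tau(\theta)\conv\lim_MN(a_M[\theta])$. In particular $\partial^\beta V_\tau(0)\conv\partial^\beta V(0)$, so (G2) follows from \eqref{L2}. Likewise $V_{\tau,\alpha}\conv V_\alpha:=\int V\chi\omega_\alpha$.

For trigonometric polynomials $p$ and $q$, \eqref{L2} and \eqref{central} give
\[
\Gamma^{1/2}(V_{\tau,\alpha}-\hat p)\,\hat q\,\Gamma^{1/2}=\Gamma^{1/2}(V_{\tau,\alpha}-\hat p)\,\Gamma^{1/2}\hat q+o(1)\qquad\text{in }\mathfrak S^1\,.
\]
Therefore $V_{\tau,\alpha}\hat q\conv V_\alpha q$. Taking $q=e_gs_f$ and using \eqref{sine}, we obtain $V_{\tau,\alpha}\hat e_g\Phi(f)\conv V_\alpha e_g\ell_f$. Now sum over $\alpha$ in \eqref{gen}, noting that $\sum_\alpha V_\alpha\omega_\alpha g=Vg$.
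\end{proof}

Lemma \ref{lem:gen}, \eqref{Fder}, \eqref{test}, and dominated convergence yield \eqref{liouville}.

\subsection{The Gibbs property}
Let $y_{ij}=(E_j-E_i)/2$, so that $p_i-p_j=2\sqrt{p_ip_j}\sinh y_{ij}$. Then
\[
\partial_tF_\tau(0;f,g)-\ii\tau\rho_\tau([\hat e_f,\hat e_g])=2\ii\tau\sum_{i,j}\sqrt{p_ip_j}\,(y_{ij}-\sinh y_{ij})\,(\hat e_f)_{ij}(\hat e_g)_{ji}\,.
\]
Since $|y-\sinh y|\le y\sinh y$, the right-hand side is $O(\tau^{-1})$ by \eqref{double} and the Cauchy--Schwarz inequality. We pass to the limit using Lemma \ref{lem:gen} and \eqref{weyl}:
\[
\ii\int e_{f+g}B_{\ii g}\,\dd\nu=2\im\sca fg\int e_{f+g}\,\dd\nu=\ii\int\partial_{\ii g}e_{f+g}\,\dd\nu\,.
\]
As $f$ and $g$ are arbitrary, this is (G3). Proposition \ref{prop:quantum} is proved.

\section{The classical problem}\label{sec:classical}

Fix a Gibbs measure $\nu$. Choose a real $\pi\in C_c^\infty(\R^d)$ with $\sum_{j\in\Z^d}\pi(\xi-j)=1$, and write $D=-\ii\nabla$. For $\hbar\in(0,1]$ the \emph{mass in the cell} $(x,j)\in\Z^{2d}$ is
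\[
n^\hbar_{x,j}(u)=\norm{\pi(\hbar D-j)u}_{L^2(Q_x)}^2\,.
\]

\begin{proposition}\label{prop:tails}
For every $r$ there is a constant $C$ such that, for all $\lambda\ge1$, $\hbar\le1/\lambda$, and $x,j\in\Z^d$, each of the bounds
\[
|V|_{r,x}\le C\lambda\,,\qquad\norm u_{-1,x}^2\le C\lambda\,,\qquad n_{x,j}^\hbar(u)\le C\hbar^{-1}\jb j^{-2}
\]
fails with $\nu$-probability at most $C\ee^{-\lambda}$.
\end{proposition}

The proof occupies the rest of this section. By translation invariance it suffices to treat $x=0$. We may take $r\ge1$ and $\lambda$ large. Put $T=1/\lambda$, $\sigma=3/5$, and $q=20$. We write $\mathrm L^p$ for $L^p([0,T],\dd t/T)$.

\subsection{The Langevin equation}
By (G3), $\int(-\ii e_gB_g-2\norm g^2e_g)\,\dd\nu=0$. This says that $\nu$ is a stationary solution of the Fokker--Planck equation of
\[
\dd u=-(h+V)u\,\dd t+\sqrt2\,\dd\mathcal W\,,
\]
where $\mathcal W$ is a complex cylindrical Wiener process. By Appendix \ref{app:super} there is a weak solution on $[0,T]$ such that $u(t)$ has law $\nu$ for every $t$. Let $X$ solve $\dd X=-hX\dd t+\sqrt2\dd\mathcal W$, starting from an independent Gaussian field with covariance $G$. Then $X$ is stationary, and $Z=u-X$ solves
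\begin{equation}\label{Z}
(\partial_t+h)Z=-V(X+Z)\,.
\end{equation}

We first check the regularity of $Z$. By Borel--Cantelli, the following local norms grow at most like a fixed power of $\jb x$, almost surely: those of $V$ in $L^2_tC^r$, of $u$ in $L^2_tH^{-1}$, of $X$ in $L^\infty_tH^{-1}$, and of $Z(0)$ in $H^{-1}$. We use the energy estimate for the heat equation in polynomially weighted spaces twice. Since $Vu\in L^1_tH^{-1}$, we get $Z\in L^2_tL^2$. Then $VZ\in L^1_tL^2$ and $VX\in L^2_tH^{-1}$, so $Z\in C_tL^2\cap L^2_tH^1$ away from $t=0$. Expanding $V_M(X+Z)$ and letting $M\to\infty$ gives
\begin{equation}\label{VXZ}
V=w*\bigl({:}|X|^2{:}+2\re\bar XZ+|Z|^2\bigr)-\mu\,.
\end{equation}
For each fixed $t$ this holds almost surely on the event that $Z(t)\in H^1_{\rm loc}$.

Split $X=X^<+X^>$ smoothly at frequency $\lambda$, and define
\[
a_x=\lambda+\norm{X^<}_{0,x}^2+\lambda^{2\sigma}\norm{X^>}_{-\sigma,x}^2+\bigl|w*{:}|X|^2{:}\bigr|_{r,x}\,.
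\]
The second and third terms are squared norms of Gaussian vectors. Their means are $O(\lambda)$ because $d\le3$, and their covariance operators are bounded. The last term has $n$-th moment at most $(Cn)^n$, by hypercontractivity and Sobolev embedding. Hence $(\E a_x(t)^n)^{1/n}\lesssim\lambda+n$. Use Minkowski's and Markov's inequalities with $n=\lambda$. Outside an event of probability $C\ee^{-\lambda}$,
\begin{equation}\label{goodX}
a_x(T)+\norm{a_x}_{\mathrm L^q}\le C\lambda\jb x\qquad\text{for all }x\,.
\end{equation}
We assume \eqref{goodX} from now on. We write $A_x\prec\lambda^s$ if $A_x\le C\lambda^s\jb x^C$ for all $x$.

\subsection{The energy estimate}
Let
\[
m_x=\norm Z_{0,x}^2\,,\qquad k_x=\norm Z_{1,x}^2\,,\qquad z_x^2=m_x+\lambda^{-2\sigma}\norm Z_{\sigma,x}^2\le m_x+\lambda^{-2\sigma}m_x^{1-\sigma}k_x^\sigma\,.
\]
In local estimates we omit a sum over boundedly many neighbours of $x$ on the right-hand side. If $\theta$ is supported near $x$, then $|\sca X{\theta Z}|\lesssim\norm\theta_{C^1}a_x^{1/2}z_x$. By \eqref{VXZ},
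\begin{equation}\label{Vbound}
\bigl|V-w*|Z|^2\bigr|_{r,x}\lesssim a_x+a_x^{1/2}z_x\,,\qquad|V|_{r,x}\lesssim m_x+a_x+a_x^{1/2}z_x\,.
\end{equation}

Let $\chi(x)=\jb{\varepsilon x}^{-N}$, with $N$ large enough to beat the polynomial growth above. Then take $\varepsilon$ small, so that $|\nabla\chi|\lesssim\varepsilon\chi$. With $v$ as in the proof of Lemma \ref{lem:four}, we have $\sca f{w*f}\gtrsim\norm{v*f}^2\gtrsim\sum_x(\int_{Q_x}f)^2$ for $f\ge0$, provided $K=[-1,1]^d$. We apply this to $f=\chi|Z|^2$. Moving one factor $\chi$ across $w$ costs $C\varepsilon\sum_x\chi(x)^2m_x^2$. Thus
\[
\int\chi^2|Z|^2\,(w*|Z|^2)\ge c\sum_x\chi(x)^2m_x^2\,.
\]
Test \eqref{Z} against $\chi^2Z$. With $y=\int\chi^2|Z|^2$, and using \eqref{Vbound}, we get
\[
y'+c\sum_x\chi(x)^2(k_x+m_x^2)\lesssim\sum_x\chi(x)^2\Bigl[(a_x+a_x^{1/2}z_x)m_x+(m_x+a_x+a_x^{1/2}z_x)a_x^{1/2}z_x\Bigr]\,.
\]
For any $\delta>0$ the bracket is at most $\delta m_x^2+C_\delta(a_x^2+a_xz_x^2)$. By Young's inequality,
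\[
a_x\lambda^{-6/5}m_x^{2/5}k_x^{3/5}\le\delta k_x+\delta m_x^2+C_\delta\lambda^{-6}a_x^5\,.
\]
Since $a_x\ge\lambda$ and $\chi^2$ is summable, we arrive at
\[
y'+cy^2+c\sum_x\chi(x)^2k_x\le\mathcal F:=C\lambda^{-3}\sum_x\chi(x)^2a_x^5\,,\qquad\int_0^T\mathcal F\,\dd t\lesssim\lambda\,.
\]
The function $\tilde y=y-\int_0^t\mathcal F$ satisfies $\tilde y'\le-c\tilde y_+^2$. Hence $\tilde y(t)\le C/t$, whatever the initial data. We conclude that
\begin{equation}\label{energy}
\sup_{[T/2,T]}m_x\prec\lambda\,,\qquad\norm{1_{[T/2,T]}k_x}_{\mathrm L^1}\prec\lambda^2\,.
\end{equation}

\subsection{Proof of Proposition \ref{prop:tails}}
We need bounds at the fixed time $T$. For $s\in[0,1]$, $t_0\ge T/2$, and $t\ge t_0+T/4$, Duhamel's formula and \eqref{energy} give
\begin{equation}\label{duh}
\norm{Z(t)}_{s,x}\lesssim\lambda^{\frac{1+s}2}\jb x^C+\sum_{x'}\ee^{-|x-x'|}\int_{t_0}^t\dd t'\,(t-t')^{-\frac{s+\sigma}2}\,|V|_{r,x'}(m_{x'}+a_{x'})^{1/2}\,.
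\end{equation}
On $[T/2,T]$, \eqref{energy} gives $\norm{z_x}_{\mathrm L^{10/3}}\prec\lambda^{1/2}$. By \eqref{Vbound}, $|V|_{r,x}\prec\lambda$ in $\mathrm L^3$ on this interval. As $\frac35+\frac13+\frac1{2q}<1$, H\"older's inequality in \eqref{duh} with $s=\sigma$ shows that $z_x\prec\lambda^{1/2}$ uniformly on $[3T/4,T]$. Hence $|V|_{r,x}\prec\lambda$ in $\mathrm L^q$ on this shorter interval. As $\frac45+\frac3{2q}<1$, we may now take $s=1$. At time $T$ we obtain
\begin{equation}\label{final}
m_x\prec\lambda\,,\qquad k_x\prec\lambda^{2+\sigma}\le\lambda^3\,,\qquad|V|_{r,x}\prec\lambda\,.
\end{equation}
Together with \eqref{goodX}, this proves the first two bounds for $u(T)$.

For the third, \eqref{final} gives $n_{0,j}^\hbar(Z)\lesssim\lambda\le\hbar^{-1}$ for all $j$. For large $|j|$ it gives $n_{0,j}^\hbar(Z)\lesssim\hbar^2|j|^{-2}\lambda^3\le\hbar^{-1}|j|^{-2}$. Finally, $n_{0,j}^\hbar(X)$ is the squared norm of a Gaussian vector. Its mean is $O(\hbar^{-1}\jb j^{-2})$ and its covariance operator has norm $O(\jb j^{-2})$. It therefore exceeds $C\hbar^{-1}\jb j^{-2}$ with probability at most $\ee^{-1/\hbar}\le\ee^{-\lambda}$. \qed

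\section{The uniqueness problem}\label{sec:unique}

\begin{proposition}\label{prop:unique}
Let $\nu$ be a Gibbs measure. Let $u$ and $u'$ be random solutions of \eqref{NLS} on an interval containing $0$, with $u(0)=u'(0)$. Suppose that, for every $t$, both $u(t)$ and $u'(t)$ have law $\nu$ and their joint law is translation invariant. Then $u=u'$ almost surely.
\end{proposition}

It suffices to prove this on $[0,t_0]$, where $t_0\in(0,1]$ depends only on $\nu$. One then iterates, and treats negative times through $\bar u(-t)$. For simplicity we write the proof for solutions on $[0,1]$. Let $V$ and $V'$ be the two potentials, and let $\delta V=V'-V$.

\subsection{Localization}
Let $M$ be a large power of two. Set $\lambda=20\log M$ and $R=M^2$, and let $\mathsf B_R$ be the ball of radius $R$ about the origin. Let $T\le1/\lambda$ be a power of two comparable to $1/\lambda$, to be chosen later. The letter $\hbar$ ranges over the powers of two in $[1/M,T]$. Define
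\[
\varpi(x)=1+\frac{\operatorname{dist}(x,\mathsf B_R)}M\,,\qquad\varpi_\hbar(x,\xi)=\varpi(x)+\frac{|\xi|}{M\hbar}\,.
\]
A cell $(x,j)$ is \emph{inner} if $\varpi_\hbar(x,j)\le M^{1/2}$. Let $V_\flat$ and $V'_\flat$ be $V$ and $V'$ multiplied by a smooth cutoff that equals one on $\mathsf B_{2R}$ and is supported in $\mathsf B_{3R}$.

Fix a large integer $r_*$. Let $\Omega$ be the event on which the following bounds hold for $(u,V)$ and for $(u',V')$.
\begin{itemize}
\item[(a)] $\int_I\norm{V_\flat(t)}_{C^{r_*}}\dd t\le C\lambda|I|$ for every dyadic interval $I\subset[0,1]$ of length $1/M$.
\item[(b)] $n_{x,j}^\hbar(u(t))\le C\hbar^{-1}\jb j^{-2}$ for all $\hbar$, all inner cells, and all $t\in[0,1]\cap M^{-1}\Z$.
\item[(c)] $\norm{u(0)}_{-1,x}+\int_0^1\norm{Vu}_{-1,x}\dd t\le M\jb x^{d+1}$ for all $x$.
\end{itemize}
Then
\begin{equation}\label{bad}
\mathbb P(\Omega^c)\lesssim M^{-1}\,.
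\end{equation}
For (a), Proposition \ref{prop:tails} gives $(\E\norm{V_\flat(t)}_{C^{r_*}}^\lambda)^{1/\lambda}\lesssim R^{d/\lambda}\lambda\lesssim\lambda$, and we use Minkowski's and Markov's inequalities. Item (b) consists of $O(M^{12})$ conditions, each of which fails with probability $O(M^{-20})$. Item (c) follows from Markov's inequality. We work on $\Omega$ until Section \ref{sec:concl}.

Let $U(t,s)$ and $U'(t,s)$ be the unitary propagators of $h+V_\flat$ and $h+V_\flat'$. Put
\[
v(t)=U(t,0)u(0)\,,\qquad v'(t)=U'(t,0)u(0)\,.
\]
Consider the norms $\norm f_{(n)}=\sum_{l+|\beta|\le n}\norm{\varpi^l(\partial/M)^\beta f}_{L^2}$ and their duals $\norm\cdot_{(-n)}$. We have $|\nabla\varpi|\le1/M$ and $\int_0^1\norm{V_\flat}_{C^{r_*}}\lesssim M$. The energy estimate for the Schr\"odinger equation then shows that $U$ and $U'$ are uniformly bounded in these norms, for $n\le r_*$ and times in $[0,1]$. On the support of $V-V_\flat$ we have $\varpi\ge M$. By (c) and Duhamel's formula, there are $n_0$ and $C_0$, depending only on $d$, such that
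\begin{equation}\label{loc}
\norm{v(t)}_{(-n_0)}\lesssim M^{C_0}\,,\qquad\norm{u(t)-v(t)}_{(-n)}\le C_nM^{C_0-n}\quad(n_0\le n\le r_*)\,.
\end{equation}
The same holds for $u'$ and $v'$. By duality, $n^\hbar_{x,j}(f)^{1/2}\le C_n\varpi_\hbar(x,j)^n\norm f_{(-n)}$. Taking $n$ large, we see that at the times in (b)
\begin{equation}\label{cells}
n_{x,j}^\hbar(v'(t))\lesssim\begin{cases}\hbar^{-1}\jb j^{-2}&\text{for inner cells},\\ M^{2C_0}\varpi_\hbar(x,j)^{2n_0}&\text{for all cells}.\end{cases}
\end{equation}

\subsection{The density response I: separated times}
Let $\varphi=V_\flat'-V_\flat$. Let $\theta(t,x)$ be real, smooth in $x$, and supported in $\mathsf B_{R+C}$, with $\int_0^1\norm{\theta(t)}_{C^{r_*}}\dd t\lesssim\lambda$. Put $A(t,s)=U(t,s)^*a_M[\theta(t)]U(t,s)$. Differentiating $\sca{v'(s)}{A(t,s)v'(s)}$ in $s$ gives
\begin{equation}\label{response}
\sca{v'(t)}{a_M[\theta(t)]v'(t)}-\sca{v(t)}{a_M[\theta(t)]v(t)}=\int_0^t\dd s\,\mathcal K(t,s)\,,
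\end{equation}
where $\mathcal K(t,s)=\sca{v'(s)}{\ii[\varphi(s),A(t,s)]v'(s)}$. We write $\norm\cdot_I$ for the norm of $L^2(I;H^r(\R^d))$.

\begin{lemma}\label{lem:rect}
There is an integer $r$, depending only on $d$, such that the following holds when $r_*$ is large enough. Let $I'$ and $I$ be dyadic intervals of length $\hbar$, with $I'$ preceding $I$. Suppose that both lie in an interval of length $n\hbar$, where $n\lesssim\log M$. Then
\[
\biggl|\int_I\dd t\int_{I'}\dd s\,\mathcal K(t,s)\biggr|\lesssim n^C\,\hbar\log M\;\norm\theta_I\norm\varphi_{I'}+M^{-10}\,.
\]
\end{lemma}

\begin{proof}
We use the calculus of Appendix \ref{app:symbols} in the variables $z=(x,\xi)$, $\xi=\hbar k$. Its rules are applied a fixed number of times, so only a fixed number $r_1$ of derivatives of the symbols enters. We choose, in this order, a large decay exponent $N$, the number $r_1$, then $r=r_1+d+1$, and finally $r_*$. In this proof all bounds hold up to a factor $Cn^C$.

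\emph{Step 1: the propagators.} Let $s_1$ be the right endpoint of $I'$. For an operator $b(t)$ put $\tilde b(t)=\ee^{\ii(t-s_1)h}b(t)\ee^{-\ii(t-s_1)h}$. Its symbol is that of $b(t)$ evaluated at $(x+2(t-s_1)\xi/\hbar,\xi)$. The unitary $\tilde U(t)=\ee^{\ii(t-s_1)h}U(t,s_1)$ solves $\ii\partial_t\tilde U=\tilde V_\flat\tilde U$. An $l$-fold commutator of $\tilde V_\flat(t)$ with $x$ and $\hbar D$ has norm at most $C(n\hbar)^l\norm{V_\flat(t)}_{C^l}$. By (a), $\lambda\hbar\le1$, and Duhamel's formula, an $l$-fold commutator of $\tilde U(t)$ has norm $O(n^{2l}\hbar^l)$. Beals' theorem gives $\tilde U(t)\in S(1)$. The same holds for $\tilde U'(t)$.

\emph{Step 2: velocity averaging.} Write $I=[t_1,t_2]$. The operator $\Theta_t=\int_{t_1}^t\widetilde{a_M[\theta]}(t')\,\dd t'$ has the symbol
\[
\Theta_t(x,\xi)=\psi\Bigl(\frac\xi{M\hbar}\Bigr)\,Y_t(x,\xi)\,,\qquad Y_t(x,\xi)=\int_{t_1}^t\dd t'\,\theta\Bigl(t',x+\frac{2(t'-s_1)}\hbar\xi\Bigr)\,.
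\]
Define the order function
\[
m_t(z)=\sup_{z'}\jb{z-z'}^{-N}\sum_{1\le|\beta|\le r_1}|\partial^\beta\Theta_t(z')|\,,
\]
so that $\nabla\Theta_t\in S(m_t)$. We claim that
\begin{equation}\label{kato}
\sum_{(x,j)\text{ inner}}\hbar^{-1}\jb j^{-2}\,m_t(x,j)^2\lesssim\log M\,\norm\theta_I^2\,.
\end{equation}
Put $\omega(\xi)=\jb\xi^{-2}\jb{\xi/M^2}^{-2}$. By Sobolev embedding, the left-hand side is bounded by $\hbar^{-1}\sum_{1\le|\beta|\le r}\int\omega\,|\partial^\beta\Theta_t|^2\dd z$. The Fourier transform of $Y_t$ in $x$ is
\[
\hat Y_t(p,\xi)=\int_{t_1}^t\dd t'\,\hat\theta(t',p)\,\ee^{2\ii(t'-s_1)p\cdot\xi/\hbar}\,.
\]
It depends only on the component of $\xi$ along $p$. Since $d\le3$, the integral of $\omega$ over any hyperplane is $O(\log M)$. Each derivative in $x$ or $\xi$ brings a factor of size at most $Cn|p|$ under the time integral. Plancherel's theorem in $t'$ therefore gives
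\[
\int\dd\xi\,\omega(\xi)\,|\widehat{\partial^\beta Y_t}(p,\xi)|^2\lesssim\hbar\log M\,|p|^{2|\beta|-1}\int_I\dd t'\,|\hat\theta(t',p)|^2\,.
\]
For $|\beta|\ge1$ there is no singularity at $p=0$, and these terms satisfy \eqref{kato}. It remains to treat the terms in which all derivatives fall on $\psi$. For these we use $\norm{Y_t(\cdot,\xi)}_{L^2}^2\le\hbar\norm\theta_I^2$ and $\int\omega\,|\partial^\beta_\xi\psi(\xi/M\hbar)|^2\dd\xi\lesssim(M\hbar)^{-1}\le1$. This proves \eqref{kato}.

On the support of $Y_t$ we have $\varpi(x)\lesssim1+|\xi|/M\hbar$. Since $\psi$ is a Schwartz function and $\varpi_\hbar$ is uniformly Lipschitz, we also have
\begin{equation}\label{decay}
m_t\lesssim\lambda\,\varpi_\hbar^{-N}\,.
\end{equation}

\emph{Step 3: including the potential.} Let $A=\int_IA(t,s_1)\,\dd t=\int_I\tilde U^*(\partial_t\Theta_t)\tilde U\,\dd t$. Integration by parts gives
\[
A=\Theta_{t_2}+\tilde U(t_2)^*[\Theta_{t_2},\tilde U(t_2)]-\ii\int_I\dd t\,\tilde U(t)^*[\tilde V_\flat(t),\Theta_t]\tilde U(t)\,.
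\]
By Step 1 and Lemma \ref{lem:calc}(i), $\nabla A\in S(m)$ with $m=m_{t_2}+\int_I\norm{V_\flat(t)}_{C^{r_*}}m_t\,\dd t$. By (a) and Minkowski's inequality, $m$ satisfies \eqref{kato} and \eqref{decay}.

For $s\in I'$ set $\varphi_U(s)=U(s_1,s)\varphi(s)U(s,s_1)$ and $B(s)=\int_{s_1-\hbar}^s\varphi_U$. Steps 2 and 3 apply to $B(s)$, with $\psi$ replaced by $1$. They give $\nabla B(s)\in S(m'_s)$, where $m'_s\lesssim1$ and $m'_s$ satisfies \eqref{kato} with $\norm\varphi_{I'}$ on the right-hand side. Lemma \ref{lem:calc}(i) now yields
\begin{equation}\label{comm}
[B(s),A]\in\hbar\,S(m\,m'_s)\,.
\end{equation}

\emph{Step 4: conclusion.} Write $v'(s)=U(s,s_1)E(s)v'(s_1)$, where $E(s)=\tilde U(s)^*\tilde U'(s)\in S(1)$. We have $\partial_sE=-\ii\varphi_UE\in\norm{\varphi(s)}_{C^{r_*}}S(1)$. The integral to be estimated equals $\sca{v'(s_1)}{\mathcal A\,v'(s_1)}$, with
\[
\mathcal A=\int_{I'}\dd s\,E^*\ii[\partial_sB,A]E=\ii[B(s_1),A]-\int_{I'}\dd s\,\bigl((\partial_sE)^*\ii[B,A]E+E^*\ii[B,A]\partial_sE\bigr)\,.
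\]
By (a), $\int_{I'}\norm\varphi_{C^{r_*}}\lesssim1$. Thus \eqref{comm} and Lemma \ref{lem:calc}(ii) bound the integral by
\[
\hbar\,\sup_s\sum_{x,j}m(x,j)\,m'_s(x,j)\,n^\hbar_{x,j}(v'(s_1))\,.
\]
By \eqref{cells}, \eqref{kato}, and the Cauchy--Schwarz inequality, the inner cells contribute $O(\hbar\log M\norm\theta_I\norm\varphi_{I'})$. The number of cells with $\varpi_\hbar\le y$ is $O(M^{3d}y^{2d})$. By \eqref{cells} and \eqref{decay}, the other cells contribute $O(M^{C_1-N/2})$, where $C_1$ depends only on $d$. This is $O(M^{-11})$ for $N$ large, and the factor $n^C$ is absorbed.
\end{proof}

\subsection{The density response II: time ordering}
Let $I_a=[aT,(a+1)T]$ for $0\le a<1/T$.

\begin{lemma}\label{lem:resp}
We have
\[
\biggl|\int_{I_a}\dd t\int_0^t\dd s\,\mathcal K(t,s)\biggr|\le CT\log M\,\norm\theta_{I_a}\sum_{b\le a}(1+a-b)^C\norm\varphi_{I_b}+1\,.
\]
\end{lemma}

\begin{proof}
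Lemma \ref{lem:rect} with $\hbar=T$ covers $s\in I_b$ for $b<a$. The triangle $\{s<t\}$ in $I_a^2$ is the union of two kinds of pieces. The first are the products of the two halves of a dyadic interval of length $2\hbar$, for $1/M\le\hbar\le T/2$. The second are triangles of side $1/M$ along the diagonal.

For each $\hbar$, Lemma \ref{lem:rect} and the Cauchy--Schwarz inequality bound the total contribution of the first kind by $C\hbar\log M\norm\theta_{I_a}\norm\varphi_{I_a}+CM^{-9}$. The main terms sum geometrically.

On the small triangles we take $\hbar=1/M$ and estimate $\mathcal K(t,s)$ pointwise. Write $f^\sharp(x)=\sup_{x'}\jb{x-x'}^{-N}\sum_{|\beta|\le r_1}|\partial^\beta f(x')|$. Step 1 above shows that $A(t,s)\in S(\jb\xi^{-N}\theta(t)^\sharp)$. We transport the commutator to the nearest time in $M^{-1}\Z$; the resulting shear in $x$ is absorbed by the decay of $\psi$. The transported commutator lies in $\hbar S(\jb\xi^{-N}\theta(t)^\sharp\varphi(s)^\sharp)$. By Lemma \ref{lem:calc}(ii) and \eqref{cells}, the inner cells contribute at most
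\[
C\sum_x\theta(t)^\sharp(x)\,\varphi(s)^\sharp(x)\lesssim\norm{\theta(t)}_{H^r}\norm{\varphi(s)}_{H^r}
\]
to $|\mathcal K(t,s)|$. The other cells are negligible, as in Step 4. Integrating over the small triangles gives $O(M^{-1}\norm\theta_{I_a}\norm\varphi_{I_a})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:unique}}\label{sec:concl}
Define
\[
\Delta_a(R)^2=\sum_{|\beta|\le r}\int_{I_a}\dd t\int_{\mathsf B_R}\dd x\,|\partial^\beta\delta V|^2\,,\qquad\theta(t,x')=\sum_{|\beta|\le r}\int_{\mathsf B_R}\dd x\,\partial^\beta\delta V(t,x)\,(\partial^\beta w)(x-x')\,.
\]
On $\Omega$ this $\theta$ satisfies the assumptions made above, and $\norm\theta_{I_a}\lesssim\Delta_a(R)$ because $w$ is smooth. Also $\norm\varphi_{I_b}\lesssim\Delta_b(3R)$. In $\Delta_a(R)^2$ we replace one factor $\delta V$ by $V'_M-V_M$. This gives
\[
\Delta_a(R)^2\le\int_{I_a}\dd t\,\bigl(\sca{u'}{a_M[\theta]u'}-\sca u{a_M[\theta]u}\bigr)+\mathcal E\,,
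\]
where
\[
\mathcal E=\sum_{|\beta|\le r}\int_0^1\dd t\int_{\mathsf B_R}\dd x\,|\partial^\beta\delta V|\,\bigl(|\partial^\beta(V-V_M)|+|\partial^\beta(V'-V'_M)|\bigr)\,.
\]
By Proposition \ref{prop:tails}, $\partial^\beta\delta V$ has moments of all orders, and the $L^2(\nu)$ norm of $\partial^\beta(V-V_M)(x)$ is $O(M^C)$. Interpolating with \eqref{VM}, its $L^p(\nu)$ norm is $O(M^{-1/3})$ for some $p>1$. Hence $\E\mathcal E\lesssim R^dM^{-1/3}$.

On $\Omega$, \eqref{loc} with $n$ large allows us to replace $u,u'$ by $v,v'$ at a cost of at most $1$. We then apply \eqref{response} and Lemma \ref{lem:resp}, and solve the quadratic inequality:
\begin{equation}\label{pathwise}
\Delta_a(R)\le CT\log M\sum_{b\le a}(1+a-b)^C\Delta_b(3R)+(\mathcal E+2)^{1/2}\qquad\text{on }\Omega\,.
\end{equation}
By translation invariance at each fixed time, $\E\Delta_a(R)^2=|\mathsf B_R|\,\delta_a^2$, where $\delta_a$ does not depend on $R$. By \eqref{bad}, the event $\Omega^c$ contributes $O(M^{-1/2})$ to $\delta_a^2$. Taking $L^2(\mathbb P)$ norms in \eqref{pathwise}, we obtain
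\[
\delta_a\le C_2T\log M\sum_{b\le a}(1+a-b)^{C_2}\,\delta_b+C_2M^{-1/6}\,.
\]
Choose $T\in[c/\log M,2c/\log M]$, with $c$ so small that $T\le1/\lambda$ and $2cC_2\sum_{l\ge0}(1+l)^{C_2}2^{-l}\le\frac12$. Then $\delta_a\le2^{a+1}C_2M^{-1/6}$. Set $t_0=c/12$. For $aT\le t_0$ we have $2^a\le M^{1/12}$, so
\[
\int_0^{t_0}\dd t\,\E|\delta V(t,0)|^2\lesssim M^{-1/6}\log M\,.
\]
Letting $M\to\infty$ shows that $V=V'$ almost everywhere on $[0,t_0]$. Hence $v=v'$ there. By \eqref{loc} and \eqref{bad}, $u=u'$ on $[0,t_0]$ almost surely. \qed

\section{Proofs of the main results}\label{sec:proofs}

\begin{lemma}\label{lem:family}
Every Gibbs measure $\nu$ has exactly one transition family. It is the law of $(u,S_tu)$ under $\nu$, where $t\mapsto S_tu$ is almost surely a solution of \eqref{NLS}.
\end{lemma}

\begin{proof}
By (G3), $\int\mathcal Le_g\,\dd\nu=0$. Appendix \ref{app:super} gives, on $[-n,n]$, a random solution with all marginals equal to $\nu$. Average the law of $(u(0),u(t))$ over translations in $\mathsf B_n$. The characteristic functionals are equicontinuous in $(t,f,g)$, so a subsequence converges as $n\to\infty$. The limit is translation invariant. Equation \eqref{liouville} passes to the limit, because the marginals are fixed and trigonometric polynomials are dense in $L^1(\nu)$. This proves existence.

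Now let $(P_t)$ and $(P'_t)$ be transition families. Apply Appendix \ref{app:super} to each, with zero drift in the first component. We obtain random solutions $u$ and $u'$ such that $(u(0),u(t))$ has law $P_t$ and $(u'(0),u'(t))$ has law $P'_t$. Couple them so that $u(0)=u'(0)$ and so that they are conditionally independent given this common value.

The law of $(u(0),u(t),u'(t))$ is the relative product of $P_t$ and $P'_t$ over their first marginal. It is therefore translation invariant. By Proposition \ref{prop:unique}, $u=u'$. Hence $P_t=P'_t$. By conditional independence, the path $u$ is almost surely a measurable function of $u(0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}
Lemma \ref{lem:family} gives (i). The map $S_t$ preserves $\nu$ and commutes with translations, because $P_t$ has marginals $\nu$ and is translation invariant. In (iii), the laws of $(u(0),u(t))$ form a transition family, so the claim follows from the lemma. Applying (iii) to $t\mapsto S_{t+s}u$ gives the group property. \qed

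\subsection{Proof of Theorem \ref{thm:main}}
The first claim is contained in Proposition \ref{prop:quantum}. Assume \eqref{static}. By Proposition \ref{prop:quantum} and Lemma \ref{lem:family}, $F_\tau$ has only one limit point. Using \eqref{central}, we get
\begin{equation}\label{strong}
\norm{\hat e_g(t)-\hat p}_2^2\to\int|e_g(u')-p(u)|^2\,P_t(\dd u,\dd u')=\int|e_g\circ S_t-p|^2\,\dd\nu
\end{equation}
for every trigonometric polynomial $p$. The right-hand side can be made arbitrarily small.

In \eqref{multi} we replace $\hat e_{f_1}(t_1),\hat e_{f_2}(t_2),\dots$ by operators $\hat p_1,\hat p_2,\dots$, one after another. By \eqref{central}, the error in step $i$ is asymptotically at most
\[
\norm{e_{f_i}\circ S_{t_i}-p_i}_{L^2(\nu)}\prod_{l<i}\sup|p_l|\,.
\]
The same bound holds on the classical side. We choose $p_i$ after $p_1,\dots,p_{i-1}$, so that this bound is small. Finally, $\rho_\tau(\hat p_1\cdots\hat p_k)\to\int p_1\cdots p_k\,\dd\nu$ by \eqref{weyl}. This proves \eqref{multi}. Then \eqref{two} follows from \eqref{sine} and $2\phi_\tau(f)=\Phi(f)+\ii\Phi(\ii f)$. \qed

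\subsection{Proof of Theorem \ref{thm:uniform}}
Let $\mathfrak K$ be the set of transition families that arise as limits in Proposition \ref{prop:quantum}. By equicontinuity, $\mathfrak K$ is compact and metrizable for pointwise convergence of characteristic functionals. For a probability measure $\Pi$ on $\mathfrak K$ put
\[
J(p,\Pi)=\int\Pi(\dd P)\int|e_g(u')-p(u)|^2\,P_t(\dd u,\dd u')\,.
\]
This function is convex in $p$, and affine and continuous in $\Pi$.

The potential $V(u)$ was defined without reference to a measure, and the bounds in (G1) and (G2) are uniform on $\mathfrak K$. Hence $\int P\,\Pi(\dd P)$ is again a transition family for a Gibbs measure. By Lemma \ref{lem:family}, $\inf_pJ(p,\Pi)=0$ for each $\Pi$. Ky Fan's minimax theorem \cite{Fan} then gives $\inf_p\max_\Pi J(p,\Pi)=0$. Choose $p$ with $\max_\Pi J(p,\Pi)\le\varepsilon/2$. By \eqref{strong}, every limit point of $\norm{\hat e_g(t)-\hat p}_2^2$ as $\tau,L\to\infty$ is at most $\varepsilon/2$. Both claims follow. \qed

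\appendix

\section{Semiclassical calculus}\label{app:symbols}

We identify a symbol $a(x,\xi)$ with its Weyl quantization $a(x,\hbar D)$, where $0<\hbar\le1$. An \emph{order function} is a function $m\ge0$ on $\R^{2d}$ with $m(z)\le C\jb{z-z'}^Nm(z')$. We write $a\in S(m)$ if $|\partial^\beta a|\le C_\beta m$. The following facts are Theorems 4.17, 4.18, 4.23, and 8.3 of \cite{Zw}.
\begin{itemize}
\item The product of operators maps $S(m_1)\times S(m_2)$ to $S(m_1m_2)$. Its symbol is $\ee^{\ii\hbar\varsigma(D_z,D_{z'})/2}a(z)b(z')|_{z'=z}$, where $\varsigma$ is the symplectic form. This formula obeys the same bounds when $\hbar$ is replaced by any number in $[-1,1]$.
\item Operators in $S(1)$ are bounded on $L^2$.
\item (Beals' theorem.) If the $l$-fold commutators of $A$ with $x$ and $\hbar D$ have norm $O(\hbar^l)$ for all $l\ge0$, then $A\in S(1)$.
\end{itemize}
In each case a given seminorm of the result is bounded in terms of finitely many seminorms of the data. The constants are uniform in $\hbar$, and depend on an order function only through $C$ and $N$. We use the facts in this finite form.

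\begin{lemma}\label{lem:calc}
\begin{itemize}
\item[(i)] If $\nabla a\in S(m_1)$ and $\nabla b\in S(m_2)$, then $[a,b]\in\hbar S(m_1m_2)$.
\item[(ii)] If $a\in S(m)$, then $|\sca f{af}|\lesssim\sum_{x,j}m(x,j)\,n_{x,j}^\hbar(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
The symbol of $[a,b]$ is
\[
\frac{\ii\hbar}2\int_{-1}^1\dd s\,\ee^{\ii s\hbar\varsigma(D_z,D_{z'})/2}\,\varsigma(D_z,D_{z'})\,a(z)b(z')\Big|_{z'=z}\,.
\]
Only $\nabla a$ and $\nabla b$ appear, which proves (i).

For (ii), choose $\pi_1\in C_c^\infty$ equal to one on the support of $\pi$. For a cell $z=(x,j)$ put $\Pi_z=\pi_1(\hbar D-j)\zeta_x$ and $f_z=1_{Q_x}\pi(\hbar D-j)f$. Then $f=\sum_z\Pi_zf_z$ and $\norm{f_z}^2=n_z^\hbar(f)$. For every $N'$ we have $\Pi_z\in S(\jb{\cdot-z}^{-N'})$. Hence $\norm{\Pi_z^*a\Pi_{z'}}\lesssim\sqrt{m(z)m(z')}\jb{z-z'}^{-2d-1}$, and Schur's test concludes the proof.
\end{proof}

\section{The superposition principle}\label{app:super}

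We use the following theorem. It is due to Ambrosio and Trevisan \cite[Theorem 7.1]{AT} for $\Sigma=0$, and to Trevisan \cite[Chapter 7]{T} in general; see also \cite[Proposition 4.13]{Re}.

\begin{theorem}
Let $(\Sigma_{ij})$ be a constant nonnegative definite matrix, and let $b_i$ be Borel functions on $\R^{\mathbb N}$. Let $(\mathsf m_t)$ be a weakly continuous curve of probability measures on $\R^{\mathbb N}$, defined on a compact interval, with $\int\dd t\int|b_i|\,\dd\mathsf m_t<\infty$ for every $i$. Put $\mathcal G=\sum_ib_i\partial_i+\frac12\sum_{i,j}\Sigma_{ij}\partial_i\partial_j$. Suppose that $\frac{\dd}{\dd t}\int F\,\dd\mathsf m_t=\int\mathcal GF\,\dd\mathsf m_t$ in the sense of distributions, for all smooth compactly supported functions $F$ of finitely many coordinates. Then the martingale problem for $\mathcal G$ has a solution with continuous coordinates and marginals $\mathsf m_t$.
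\end{theorem}

We apply it in the coordinates $\ell_{f_i}(u)$, for a countable dense family $f_i\in C_c^\infty$. The hypothesis for general $F$ follows from that for the exponentials $e_f$ by Fourier inversion. For \eqref{NLS} we take $b_i=B_{\ii f_i}$ and $\Sigma=0$. For the Langevin equation we take $b_i=-B_{f_i}$ and $\Sigma_{ij}=4\re\sca{f_i}{f_j}$; L\'evy's theorem then identifies the martingale part with $\sqrt2\,\mathcal W$.

In both cases $\int\norm{(h+V)u}_{-3,x}\,\dd\nu$ is finite and independent of $x$. So the time integral of the drift converges almost surely in $\mathcal S'$. The integral equation then defines a continuous $\mathcal S'$-valued version of the process.

\end{document}
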